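\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\bn}{\bar\nu}

\title{Magnetic Lorentz gas at fixed density:\\
delocalization up to the percolation threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
A charged particle moves in the plane under a uniform transverse magnetic field and is
reflected by Poisson distributed hard obstacles. The obstacles are small disks whose shapes
carry smooth, frozen, independent perturbations, smaller than any power of the radius. We keep
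all parameters fixed and let time go to infinity. We prove that the particle is delocalized
and chaotic with positive probability at densities ranging from the Boltzmann-Grad regime down
to the percolation threshold of Kuzmany and Spohn, which is thus asymptotically sharp for small
obstacles. In the Boltzmann-Grad regime, all but a vanishing fraction of the non-circling
particles are delocalized. The proof does not rely on an invariant cone field.

\begin{center}{\bf R\'esum\'e}\end{center}

\noindent
Une particule charg\'ee, soumise \`a un champ magn\'etique uniforme, rebondit sur des obstacles
poissonniens, qui sont de petits disques tr\`es l\'eg\`erement d\'eform\'es au hasard. \`A
densit\'e fix\'ee et en temps infini, nous \'etablissons la d\'elocalisation et la positivit\'e
de l'exposant de Lyapunov, depuis le r\'egime de Boltzmann-Grad jusqu'au voisinage du seuil de
percolation.
\end{abstract}

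\noindent
{\it Keywords:} Lorentz gas; magnetic field; fixed density; metal-insulator transition;
Lyapunov exponent; continuum percolation.

\section{Introduction}

Let $c_1,c_2,\dots$ be the points of a Poisson process of intensity $\mu$ in $\R^2$. Around
each $c_i$ we place a convex hard obstacle $O_i$, very close to the disk of radius $\e$.
Overlaps are allowed. A point particle of unit speed starts from the origin in a uniformly
distributed direction, and $X(t)$ is its position at time $t$. A constant magnetic field bends
its free flights into counterclockwise circular arcs, and its collisions are elastic. The
Larmor radius is our unit of length. We write $\PP_\e,\EE_\e$ for the probability and the
expectation, conditioned on the origin being uncovered.

Two elementary mechanisms trap the particle. First, its Larmor circle may meet no obstacle.
This event, denoted by $\mathcal C$, has probability close to $e^{-4\pi\e\mu}$. Second, the
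particle can pass from one obstacle to another only if their centers are at distance at most
$2(1+2\e)$. Let $\mu_c\approx0.36$ be the critical intensity for the percolation of unit disks
with Poisson centers. By scaling,
\begin{equation}\label{eq:sub}
\mu(1+2\e)^2<\mu_c\quad\Longrightarrow\quad\text{almost surely, every trajectory is bounded.}
\end{equation}
The question is whether the particle escapes when neither mechanism prevents it.

In the Boltzmann-Grad limit $\e\to0$, $\e\mu=\bar\mu$, Bobylev, Maa\o, Hansen and Hauge
\cite{BMHH,BMHH1} found that a particle either circles or wanders among infinitely many
obstacles, and they obtained a kinetic equation with memory. Nota, Saffirio and Simonella
\cite{NSS} proved convergence to this process on bounded time intervals. Diffusion in a joint
limit was obtained in \cite{NNS}, and by Lutsko and T\'oth \cite{LT} for times
$o(1/(\e|\log\e|))$. These theorems do not address infinite times at fixed $\e$. In \cite{LT},
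the invariance principle at fixed parameters is posed as an open problem, under the assumption
that unbounded motion has positive probability. Kuzmany and Spohn \cite{KS} identified the
threshold in \eqref{eq:sub}, and pointed out that hopping might already be suppressed before it
is reached; see \cite{SFHF} for simulations. To our knowledge, unbounded motion had not been
shown to have positive probability for any density and any nonzero field.

The difficulty is that the field refocuses trajectories. A collision stretches small
separations by a factor of order $1/\e$, but a flight close to a half circle can turn the
stretched direction into the one which is contracted next. Such flights occur at every
density. They defeat the cone criteria of \cite{Ta,Gu}, and two disks already support elliptic
orbits \cite{BK}. One has to show that the rare contractions do not undo, over long times, all
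the expansion gained before.

We do this for obstacles which are not exactly round. Fix an even function
$\Theta\in C^\infty(\R)$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, with
$\|\Theta\|_{C^r}\le e^{Cr^2}$ for all $r\ge1$. Let $\Theta_{k,j}(\theta)$ be the
$2\pi$-periodization of $\Theta(2^k\theta/2\pi-j)$. The support function of $O_i-c_i$ is
$\e(1+h_i)$, where the $h_i$ are independent copies of
\begin{equation}\label{eq:shape}
h(\theta)=\delta\sum_{k\ge3}e^{-k\log^8k}\sum_{0\le j<2^k}\Theta_{k,j}(\theta)\,
\xi_{k,j}\cdot(\cos\theta,\sin\theta,1),
\end{equation}
and the $\xi_{k,j}$ are independent and uniform in $[-1,1]^3$. The amplitude is any number with
\begin{equation}\label{eq:delta}
\exp(-\e^{-1/100})\le\delta\le\exp(-\log^2\e).
\end{equation}
The obstacles are therefore $C^\infty$ and strictly convex. In every $C^r$ norm they differ
from disks by less than any power of $\e$. They are sampled once, and the motion is
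deterministic.

We call the particle \emph{delocalized} if the fraction of time that it spends in any bounded
set tends to zero. We call it \emph{chaotic} if the derivative of the center of its Larmor
circle, with respect to the initial center, grows exponentially in time. Let $\mathcal W$ be
the event that it has both properties.

\begin{theorem}\label{thm:main}
Fix $\bar\mu>0$ and assume \eqref{eq:delta}.

\smallskip\noindent
{\rm(a)} For every $\mu_*>\mu_c$ there is $\e_0>0$ such that, whenever $\e<\e_0$ and
$\mu_*\le\mu\le\bar\mu/\e$,
\[
\PP_\e(\mathcal W)>0 .
\]
In particular $t^{-1}\int_0^t\EE_\e|X(s)|^2ds\to\infty$ as $t\to\infty$.

\smallskip\noindent
{\rm(b)} If $\mu=\bar\mu/\e$, then
\[
\lim_{\e\to0}\PP_\e(\mathcal C)=e^{-4\pi\bar\mu},\qquad
\lim_{\e\to0}\PP_\e(\mathcal W)=1-e^{-4\pi\bar\mu}.
\]
\end{theorem}

Together with \eqref{eq:sub}, part (a) locates the metal-insulator transition for small
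obstacles. Part (b) shows that the alternative between circling and wandering survives when
$t\to\infty$ is taken before $\e\to0$. The result has three limitations.

\smallskip\noindent
(i) Exactly round disks are not covered. The randomness of the shapes is needed only for
Lemma \ref{lem:resample}. For round disks, Theorem \ref{thm:main} would follow from the bound
in Proposition \ref{prop:lyap}.

\noindent
(ii) We obtain no rate of spreading, and in particular no invariance principle.

\noindent
(iii) The threshold is identified only in the limit of small obstacles.

\smallskip
The proof begins with a lower bound on the Lyapunov exponent. We compare the growth over $n$
and $2n$ steps, as in \cite{GS}. If a collision is far from all the others on the same
obstacle, we can vary the shape there without affecting the rest of the orbit. This excludes
cancellations by an estimate in the spirit of Wegner \cite{We}. The main point is to find such
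collisions. We show that one very close return forces many moderately close returns, so that
an orbit without isolated collisions has a short description. Yomdin's method \cite{Yo} then
shows that such orbits rarely expand. To pass from expansion to delocalization we use
hyperbolic times \cite{ABV}, a percolating family of passages between obstacles, and a form of
Hopf's argument.

Related results on positive exponents in the presence of tangencies use noise renewed at each
step \cite{BXY}, or a specially designed perturbation \cite{BT}. The unperturbed standard map
is treated in the recent preprints \cite{OA,Sl}, which we do not use. Close returns under a
frozen random perturbation were studied in \cite{KH}, and Yomdin's method for curves is central
in \cite{Bu}.

Section \ref{sec:process} describes the collision process, Section \ref{sec:lyap} estimates its
Lyapunov exponent, and Section \ref{sec:proof} completes the proof of Theorem \ref{thm:main}.

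\section{The Lorentz process}\label{sec:process}

From now on $\e$ is small, $\mu_c\le\mu\le\bar\mu/\e$ and $L:=\log(1/\e)$. The positive
constants $C,c$ depend only on $\bar\mu$ unless stated otherwise, and $a\asymp b$ means
$ca\le b\le Ca$. We write $u^\perp$ for the rotation of $u$ by $+\pi/2$, and
$(a\otimes b)u=(b\cdot u)a$. The law of the obstacles with an additional one centered at the
origin is denoted by $\PP^0$. Expectations of sums over obstacles are computed with the Mecke
formula \cite{LP}. Splitting the sum in \eqref{eq:shape} at $\log^8k=r$ gives
\begin{equation}\label{eq:Cr}
\|h\|_{C^r}\le\delta\exp\exp(Cr^{1/8}).
\end{equation}

With $\n=(\cos\theta,\sin\theta)$, the boundary of $O_i$ is the curve
$x(\theta)=c_i+\e(1+h_i)\n+\e h_i'\n^\perp$. Its radius of curvature is
$\varrho=\e(1+h_i+h_i'')$, and $x'=\varrho\,\n^\perp$. A collision is specified by
$(i,\theta,\varphi)$ with $|\varphi|<\pi/2$. The velocities and the Larmor centers before and
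after it are
\[
v^\pm=\pm\cos\varphi\,\n+\sin\varphi\,\n^\perp,\qquad q^\pm=x(\theta)+(v^\pm)^\perp .
\]
We identify a unit circle with its center. Both maps $(\theta,\varphi)\mapsto q^\pm$ have
Jacobian $\varrho\cos\varphi$, and for $\varphi=\pm\pi/2$ they trace two disjoint Jordan
curves. Hence they are diffeomorphisms onto the region $A_i$ between these curves. Up to an
error $O(\e\delta)$, this region is the annulus $||q-c_i|-1|<\e$. A unit circle enters $O_i$ if
and only if its center lies in $A_i$, and it then enters exactly once. The map
$\Phi_i:q^-\mapsto q^+$ preserves area and extends continuously, as the identity, to
$\partial A_i$. Differentiating the formulas above gives
\begin{equation}\label{eq:DPhi}
D\Phi_i=I+2\tan\varphi\;\n^\perp\otimes\n+\frac{2}{\varrho\cos\varphi}\,v^+\otimes(v^-)^\perp .
\end{equation}

For a round disk, $\Phi_i$ is a twist. In polar coordinates $(\Delta,\omega)$ about $c_i$ it
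reads
\begin{equation}\label{eq:twist}
(\Delta,\omega)\mapsto(\Delta,\omega+\beta(\Delta)),\qquad
\cos\frac\beta2=\frac{\Delta^2-1+\e^2}{2\e\Delta}.
\end{equation}
Here $\beta$ decreases from $2\pi$ to $0$ across the annulus, with
$-\beta'\asymp1/(\e\cos\varphi)$, $|\beta''|\le C\e^{-2}\cos^{-3}\varphi$ and
$d\beta/d\varphi\asymp1$. At each self-recollision, $\theta$ advances by $\beta$ and $\varphi$
is unchanged.

Set $K:=\lceil\e^{-2}\rceil$. In the region $\cos\varphi\ge\e^4$, our map $\Phi_i$ is within
$\delta\e^{-C}$ of the twist in $C^3$, while the first $K$ iterates of the twist have
derivatives of order at most four bounded by $\e^{-C}$. By \eqref{eq:delta}, in the region
$\cos\varphi\ge\e^3$ the first $K$ iterates of $\Phi_i$ differ from those of the twist, in
$C^2$, by less than any power of $\e$. We shall use \eqref{eq:twist} for these iterates
without further comment.

\begin{definition}[Collision process]
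We consider only collisions whose point $x(\theta)$ lies in no other obstacle. The map $F$
sends a collision $z$ to the next one. The data of $F^az$ are denoted by
$i_a,\theta_a,\varphi_a$, and its incoming center by $q_a$, so that
$q_{a+1}=\Phi_{i_a}(q_a)$.
\end{definition}

In a fixed configuration, $F$ is defined almost everywhere, is invertible and preserves the
area $dq^-=dq^+$. Seen from the current obstacle, it therefore preserves the measure
$\nu:=\PP^0\otimes dq^\pm$ on collisions with the obstacle at the origin. The mass of $\nu$ is
$(4\pi+o(1))\e$. If $\mathsf t\in(0,2\pi]$ is the duration of the incoming flight, Campbell's
formula gives
\begin{equation}\label{eq:susp}
\PP_\e(\text{the first collision belongs to }S)
=\frac{\mu}{2\pi\,\PP(\text{origin uncovered})}\int_S\mathsf t\,d\nu .
\end{equation}

Near the percolation threshold, the particle hits an obstacle about $1/\e$ times before leaving
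it. It is convenient to group these collisions.

\begin{definition}[Transition, daisy and step]
Collision $a$ is a transition if $i_a\ne i_{a-1}$. A daisy is the string of collisions from a
transition up to, and excluding, the next one. On orbits which have transitions, collision $a$
belongs to the set $Y$ if one of the following holds: it is a transition;
$\min(\cos\varphi_{a-1},\cos\varphi_a)<\e^2$; or the last transition occurred a multiple of $K$
collisions earlier. A step is the string of collisions from an element of $Y$ up to, and
excluding, the next one.
\end{definition}

The transitions have $\nu$-measure $\asymp\mu\e^2$, and the rest of $Y$ has measure $O(\e^3)$.
Let $\bn$ be the normalized restriction of $\nu$ to $Y$, and let $G$ be the first return map to
$Y$. Then $G$ preserves $\bn$, and for any set $S$ of collisions
\begin{equation}\label{eq:count}
\bn(\text{the step contains a collision in }S)\le\nu(S)/\nu(Y)\le C\nu(S)/(\mu\e^2).
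\end{equation}

Transitions are compared with the following probability $\QQ$. Sample $\PP^0$, choose $q$
uniformly in $\{||q|-1|\le2\e\}$, and add an obstacle whose center $c_-$ is uniform in
$\{||c-q|-1|\le2\e\}$. The restriction of $\bn$ to transitions is at most $C\QQ$, if $q$ is the
incoming center and $c_-$ the center of the previous obstacle. Let $\gamma$ be the angle
between $q-c_-$ and $q$. It follows that
\begin{equation}\label{eq:angles}
\bn\big(\text{transition},\ \min(|\sin\gamma|,\cos\varphi)\le t\big)\le Ct .
\end{equation}

A step is either a single collision, or a string of $m\le K$ collisions with one obstacle, all
with $\cos\varphi\ge\e^2$. Let $D(z)=D\Phi_i^m(q_0)$ be its derivative and
$\lambda:=\log\|D\|$. By \eqref{eq:DPhi} in the first case and \eqref{eq:twist} in the second,
\begin{equation}\label{eq:step}
D=\sigma\big((e^+)^\perp\otimes e^-+O(\e)\big),\qquad|\sigma|\asymp\frac{m}{\e\cos\varphi_0},
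\end{equation}
where $e^-,e^+$ are the unit vectors pointing from $c_i$ to the first and last Larmor centers
of the step. In particular
\begin{equation}\label{eq:lambda}
\lambda\ge L-C,\qquad\int\lambda^2\,d\bn\le CL^2 .
\end{equation}

We end this section by measuring the distance to the singularities.

\begin{definition}[Regular circle]
Let $\eta\le\e$. A center $q$ is $\eta$-regular if its distance to every $\partial A_i$ is at
least $\eta$, and if the points where its circle crosses boundaries of obstacles are at mutual
distance at least $\eta$.
\end{definition}

We have
\begin{equation}\label{eq:irr}
\nu(q_0\text{ is not }\eta\text{-regular})\le C\eta .
\end{equation}
Indeed, the first condition and the case of two different obstacles in the second are handled
by the Mecke formula. Two crossings of one obstacle at distance less than $\eta$ require
$\cos\varphi\le C\eta/\e$.

If $q$ is $\eta$-regular, then all circles centered in $B(q,\eta^C)$ cross the same boundaries
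in the same cyclic order, with $\cos\varphi\ge c\eta$. On this ball, \eqref{eq:Cr} and the
inverse function theorem give
\begin{equation}\label{eq:high}
\|D^k\Phi_i\|\le\eta^{-Cr}\exp\exp(Cr^{1/8}),\qquad1\le k\le r .
\end{equation}

\begin{definition}[Radius of a step]\label{def:radius}
For $z\in Y$, let $d(z)$ be the supremum of the numbers $d\le\e/\|D\|$ with the following two
properties on $B(q_0,d)$. Each of the outgoing circles $\Phi_i^l(q)$, $1\le l\le m$, leads to
the same next obstacle as for $q=q_0$. Moreover $\|D^2\Phi_i^m\|\le\|D\|/d$. We define
$\zeta\ge0$ by $d(z)=\e\,e^{-\lambda-\zeta}$.
\end{definition}

\begin{lemma}\label{lem:zeta}
As $\e\to0$, $\int\zeta\,d\bn=o(L)$.
\end{lemma}

\begin{proof}
If all circles of the step are $\eta$-regular, then $d(z)\ge\eta^C$. By \eqref{eq:count} and
\eqref{eq:irr}, $\zeta/L$ is therefore uniformly integrable. It remains to show that it tends
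to zero in probability.

Fix a small $\alpha>0$. With probability $1-o(1)$ the step has three properties:
\begin{itemize}
\item $\cos\varphi_0\ge\e^\alpha$;
\item its circles stay at distance $\e^{1+\alpha}$ from $\partial A_j$, for all $j\ne i$;
\item the obstacles met by any one of its circles have centers at mutual distance at least
$10\e$.
\end{itemize}
The first follows from \eqref{eq:angles}. The other two follow from \eqref{eq:count}, because
the corresponding exceptional collisions have $\nu$-measure at most $C\mu\e^{2+\alpha}$.

Take $d=\e^{1+2\alpha}/\|D\|$. By \eqref{eq:twist}, the images of $B(q_0,d)$ stay within
$C\e^{1+2\alpha}$ of the orbit, so they meet the same disjoint obstacles in the same order.
Also $\|D^2\Phi_i^m\|\le C\e^{-\alpha}\|D\|^2\le\|D\|/d$. Hence $\zeta\le2\alpha L$.
\end{proof}

\section{The Lyapunov exponent}\label{sec:lyap}

Let $D^{(n)}(z)=D(G^{n-1}z)\cdots D(z)$. By Kingman's theorem the limit
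$\chi=\lim n^{-1}\log\|D^{(n)}\|$ exists almost everywhere, and
\[
\chi_n:=\frac1n\int\log\|D^{(n)}\|\,d\bn\longrightarrow\int\chi\,d\bn .
\]
This section is devoted to the following estimate.

\begin{proposition}\label{prop:lyap}
We have $\int\chi\,d\bn\ge\int\lambda\,d\bn-C$.
\end{proposition}

Since $\int\chi\,d\bn\le\int\lambda\,d\bn$, this says that cancellations cost only a bounded
factor per step. In the Boltzmann-Grad regime the mean of $m$ is bounded, and \eqref{eq:step}
yields $\int\chi\,d\bn=\log(1/\e)+O(1)$. This is Krylov's law, here at fixed density.

We first treat the times at which no flight close to a half circle has yet occurred.

\begin{lemma}\label{lem:initial}
For $n_0:=\lceil\e^{-1/20}\rceil$ we have $\chi_{n_0}\ge\int\lambda\,d\bn-C$.
\end{lemma}

\begin{proof}
By \eqref{eq:angles}, outside an event of probability $C\e^{1/20}$ the first $n_0$ steps all
begin with a transition with $|\sin\gamma|\ge\e^{1/10}$. Consider a vector at an angle
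$O(\e^{9/10})$ from the line spanned by the vector $(e^+)^\perp$ of the previous step. By
\eqref{eq:step}, the present step multiplies its length by at least $c\|D\||\sin\gamma|$, and
reproduces the condition on the angle. We sum the logarithms and integrate. The mean of
$|\log|\sin\gamma||$ over transitions is bounded by \eqref{eq:angles}, and the exceptional
event costs $o(1)$ by \eqref{eq:lambda}.
\end{proof}

It now suffices to prove that
\begin{equation}\label{eq:double}
\chi_n-\chi_{2n}\le C/\log^2n\qquad\text{for all }n\ge n_0,
\end{equation}
and to sum over $n=2^jn_0$. Fix such an $n$, and set
\[
\ell=\log n,\qquad\eta=n^{-100},\qquad N=2nK\le n^{42}.
\]
Note that $1/\e\le n^{20}$ and $\log(1/\delta)\le n^{1/4}$. The \emph{string} is the sequence
of the at most $N$ collisions in the first $2n$ steps. An event is \emph{negligible} if its
$\bn$-probability is at most $C/n$. By \eqref{eq:count}, if $\nu(S)\le n^{-50}$ then it is
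negligible that the string has a collision in $S$.

\begin{definition}[Close and isolated collisions]
Two collisions are $\tau$-close if they are on the same obstacle and their angles $\theta$
differ by at most $\tau$. A collision is $\tau$-isolated in an interval of collisions if no
other collision of that interval is $\tau$-close to it.
\end{definition}

For $\tau<\eta$, let $k$ be the least integer with $6\pi2^{-k}<\tau$, and put
$a_k=\e\delta e^{-k\log^8k}$ and $W(\tau)=2^ka_k^{-3}$.

\begin{lemma}\label{lem:resample}
Restrict $\nu$ to configurations with at most $n^{200}$ centers in $B(0,5)$, and let
$\tau<\eta$.

\noindent
{\rm(a)} Let $b\ge1$ and $\tau'\le\tau^2$. Consider the event that $q_1$ and $q_b$ are
$\eta$-regular, that collisions $0$ and $b$ are $\tau'$-close, and that $0$ is $\tau$-isolated
in $[0,b-1]$. Its measure is at most $n^CW(\tau)\sqrt{\tau'}$.

\noindent
{\rm(b)} Let $a\le0\le b$, and let $P$ and $Q$ be the products of the derivatives $D\Phi$ over
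the collisions in $[a,-1]$ and in $[1,b]$. For $t>0$,
\[
\nu\Big(0\text{ is }\tau\text{-isolated in }[a,b],\quad
\|Q\,D\Phi_{i_0}(q_0)\,P\|\le t^3\|Q\|\|P\|\Big)\le n^CW(\tau)\,t .
\]
\end{lemma}

\begin{proof}
Fix $j$ such that $\theta_0$ lies in the interval $|\theta-2\pi j2^{-k}|\le2\pi2^{-k}$, on which
$\Theta_{k,j}=1$. There are $2^k$ choices. We condition on all the randomness of the obstacles
except the vector $\xi=\xi_{k,j}$ of the obstacle at the origin. By the definition of $\nu$, we
may also fix either $q_0$ or $q_1$.

Call \emph{the arc} the part of the boundary of this obstacle where $\theta$ lies in the
support of $\Theta_{k,j}$. The rest of the boundary does not depend on $\xi$. By isolation,
collision $0$ is the only collision of the given interval on the arc. We use two observations.

First, fix a center $q$ and a length. As $\xi$ varies, there are at most $n^{200}$ sequences of
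consecutive collisions of this length which avoid the arc and have $q$ as first incoming
center. Indeed, the choice of the first obstacle determines the first collision. Two such
sequences which agree up to some collision also agree at the next one, since neither
trajectory can pass through the part of the boundary that does not depend on $\xi$. The same
holds, backward in time, when the last outgoing center is prescribed.

Second, on the interval where $\Theta_{k,j}=1$ we have
\[
x(\theta)=\bar x(\theta)+a_k(\xi^1,\xi^2)+a_k\xi^3\n,\qquad
\varrho(\theta)=\bar\varrho(\theta)+a_k\xi^3,
\]
with $\bar x,\bar\varrho$ independent of $\xi$. Let $\alpha^\pm$ be the polar angle of $v^\pm$.
Since $x(\theta_0)=q^\pm-(v^\pm)^\perp$, for fixed $q^\pm$ the vector $a_k\xi$ is a
$C$-Lipschitz function of $(\theta_0,\alpha^\pm,\varrho(\theta_0))$. Consequently
\begin{equation}\label{eq:density}
\text{the probability that }(\theta_0,\alpha^\pm,\varrho(\theta_0))\in U
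\text{ is at most }Ca_k^{-3}|U| .
\end{equation}

(a) Regularity excludes $b=1$. Fix $q_1$. By the first observation, $q_b$ has at most $n^{200}$
possible values. The circle $q_1$ leaves the obstacle at $\theta_0$, the circle $q_b$ enters it
at $\theta_b$, and both have $\cos\varphi\ge c\eta$. Since $\tau'\le\eta^2$, this implies
$|q_1-q_b|\ge c\eta$. The point $x(\theta_0)=q_1-(v^+)^\perp$ lies within $\tau'$ of the circle
$q_b$. This confines $\alpha^+$ to a set of measure $C(\tau'/\eta)^{1/2}$, and
\eqref{eq:density} gives the claim.

(b) Fix $q_1$. Then $Q$ has at most $n^{200}$ possible values. For each of them, the inequality
$|Qv^+|\le t\|Q\|$ confines $\alpha^+$ to a set of measure $Ct$. The inequality
$|P^T(v^-)^\perp|\le t\|P\|$ is treated in the same way, by fixing $q_0$.

Suppose that neither inequality holds, and fix $q_0$. The pair $(\theta_0,\alpha^-)$ determines
$v^\pm,\varphi_0$ and $q_1$, and hence determines $(P,Q)$ up to $n^{400}$ possibilities. For
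each of them, \eqref{eq:DPhi} shows that $Q\,D\Phi\,P$ is an affine function of $1/\varrho$,
whose linear part has norm at least $2t^2\|Q\|\|P\|$. The event in (b) thus confines $\varrho$
to a set of measure at most $t$. We conclude by \eqref{eq:density}.
\end{proof}

We apply the lemma on a sequence of scales. With a sufficiently large constant $C_1$, set
\[
\tau_0=\exp(-e^{\ell^{2/3}}),\qquad\tau_{j+1}=\big(n^{C_1}W(\tau_j/2)\big)^{-2},\qquad
J=\Big\lfloor\frac{\ell}{40\log\ell}\Big\rfloor,\qquad M=2^J .
\]
As long as $g_j:=\log(1/\tau_j)$ is at most $n^{1/2}$, we have
$g_{j+1}\le\ell^9\max(g_j,n^{1/4})$. Hence $g_{J+1}\le n^{1/2}$. From now on, \emph{isolated}
means $\tau_J$-isolated in the whole string. Outside a negligible event the following hold.

\begin{itemize}
\item[(G1)] All circles of the string are $\eta$-regular. There are at most $n^{200}$ centers in
$B(0,10N)$. No two collisions of the same step are $\eta$-close.
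\item[(G2)] For $j<J$, between any two $\tau_{j+1}$-close collisions of the string there is a
third one, which is $\tau_j$-close to both.
\item[(G3)] If $P$ and $Q$ are the products of the derivatives before and after an isolated
collision, then the product over the whole string has norm at least
$e^{-3\sqrt n}\|Q\|\|P\|$.
\end{itemize}

Properties (G2) and (G3) follow from Lemma \ref{lem:resample} and a union bound. The first two
claims in (G1) follow from \eqref{eq:irr} and Markov's inequality. For the third, fix $\theta_0$
and $l<K$. By \eqref{eq:twist}, the function $\varphi_0\mapsto\theta_l-\theta_0$ has derivative
$\asymp l$, so it is within $\eta$ of $2\pi\mathbb Z$ on a set of measure $C\eta$.

\begin{lemma}\label{lem:recurrence}
Assume {\rm(G1)} and {\rm(G2)}. Then one can select at most $4n\ell^2/M$ steps of the string
such that every collision which is not isolated is $n\tau_0$-close to a collision of a selected
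step.
\end{lemma}

\begin{proof}
A collision which is not isolated belongs to a $\tau_J$-close pair. By (G2), a
$\tau_{j+1}$-close pair splits into two consecutive $\tau_j$-close pairs. After $J$ splittings
we obtain $M+1$ collisions, all $n\tau_0$-close to the given one. By (G1) they belong to
different steps.

Now select each step independently with probability $\ell^2/M$. The probability of missing the
$M+1$ steps of some collision is at most $Ne^{-\ell^2}<1/2$. The probability of selecting more
than $4n\ell^2/M$ steps is at most $1/2$.
\end{proof}

\begin{lemma}\label{lem:yomdin}
Outside a negligible event, the derivative along any sequence of consecutive steps of the
string which contains no isolated collision has norm at most $e^{n/\ell^2}$.
\end{lemma}

\begin{proof}
We may assume (G1) and (G2). By stationarity and a union bound, we may also place the first
step of the sequence at time zero and fix the number of its steps. Fix the obstacles. It is
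enough to show that the initial centers of the offending sequences form a set of area at most
$\exp(-n/2\ell^2)$.

Put $r=\lceil\ell^4\rceil$ and $d_*=\tau_0^{1/3}$. We cut the sequence into $b\le2n/r$ blocks of
$r$ steps. The derivative of a regular step, or of any part of it, is at most $n^C$.
Discarding the last incomplete block therefore changes the norm by a factor at most $n^{Cr}$.
Let $q^{(0)},\dots,q^{(b)}$ be the Larmor centers at the ends of the blocks.

\smallskip
\emph{Coding.} For each step selected in Lemma \ref{lem:recurrence}, record its obstacle, its
number of collisions, and its initial center with precision $\tau_0$. These data determine a
set $\mathcal S$ of at most $N$ points such that every collision point of the sequence is
within $n^C\tau_0$ of $\mathcal S$.

For $0<j<b$, the circle $q^{(j)}$ passes through two collision points of the sequence, which
are at distance at least $\eta$ from each other. Two elements of $\mathcal S$ and a choice of
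side thus determine $q^{(j)}$ up to $n^C\sqrt{\tau_0}\le d_*/2$. We record these choices. We
also record $q^{(0)}$ and $q^{(b)}$ with the same precision, and the first obstacle and the
number of collisions of each block. The logarithm of the number of possible records is at most
\[
Cg_0\,(1+n\ell^2/M)+Cb\,\ell\le Cn/\ell^3,
\]
since $g_0=\exp(\ell^{2/3})$ and $M\ge\exp(c\ell/\log\ell)$.

\smallskip
\emph{Local maps.} Fix a record and one orbit realizing it, with centers $\bar q^{(j)}$. Let
$f_j$ be the composition of the maps $\Phi_i$ along its $j$-th block. On
$B(\bar q^{(j)},3d_*)$, the derivative between any two collisions of the block is at most
$\Lambda:=n^{Cr}$, and $3d_*\Lambda\le\eta^C$. By regularity, every orbit with the same record
follows the same obstacles and satisfies $q^{(j+1)}=f_j(q^{(j)})$.

We also need higher derivatives. Let $\Psi_l$ be the composition of the first $l$ maps of the
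block, and let $2\le k\le r$. By Fa\`a di Bruno's formula, $D^k\Psi_l-D\Phi\,D^k\Psi_{l-1}$ is a
sum of at most $r^r$ terms
\[
D^s\Phi\,(D^{k_1}\Psi_{l-1},\dots,D^{k_s}\Psi_{l-1}),\qquad s\ge2,\quad k_1+\dots+k_s=k .
\]
We solve this linear recursion in $l$ and argue by induction on $k$. This gives
$\|D^kf_j\|\le\Xi^{2k-1}$, where $\Xi$ is $N\Lambda r^r$ times the bound \eqref{eq:high}. Since
$\log\Xi\le\exp(C\ell^{1/2})$, we have $\Xi^3d_*\le1$. Therefore the rescaled maps
\[
\tilde f_j(y)=\big(f_j(\bar q^{(j)}+d_*y)-\bar q^{(j+1)}\big)/d_*,\qquad|y|\le3,
\]
satisfy $\|D^k\tilde f_j\|\le\Lambda$ for $1\le k\le r$. The rescaled orbits with the given
record stay in the unit ball.

\smallskip
\emph{Counting curves.} This is Yomdin's argument in dimension one. Call a curve
$\Gamma:[0,1]\to\R^2$ \emph{tame} if $|\Gamma^{(k)}|\le1$ for $1\le k\le r$. Pieces of curves
will always be reparametrized affinely by $[0,1]$.

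Let $\Gamma$ be a tame curve which meets the unit ball. Then
$|(\tilde f_j\circ\Gamma)^{(r)}|\le r^r\Lambda$. Cut $\tilde f_j\circ\Gamma$ into
$\lceil r\Lambda^{1/r}\rceil$ equal pieces. Each piece is within distance $1$, in $C^r$, of its
Taylor polynomial $\mathsf p$ of degree $r-1$. Its part in the unit ball is contained in
$\{|\mathsf p|\le2\}$, which is a union of at most $r$ intervals. On each of these, Markov's
inequality gives $|\mathsf p^{(k)}|\le2(2r^2)^k$, so that a further subdivision into $6r^2$
pieces produces tame curves. In total, the part of $\tilde f_j\circ\Gamma$ in the unit ball is
covered by $12r^4\Lambda^{1/r}\le n^C$ tame pieces.

Start from a horizontal or vertical chord of the unit ball and iterate $b$ times. We obtain at
most $2n^{Cb}\le\exp(Cn/\ell^3)$ curves of length at most one. Hence the points of the chord
which have the given record, and where the derivative along the chord exceeds
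$\frac12n^{-Cr}e^{n/\ell^2}$, have measure at most $\exp(Cn/\ell^3-n/\ell^2)$. An offending
orbit has such a derivative in one of the two directions. Fubini's theorem and the bound on the
number of records finish the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lyap}]
Let $P$ and $Q$ be the derivatives along the first and the last $n$ steps of the string. All
our matrices have determinant one, so each has the same norm as its inverse. We work outside
the negligible events above.

If the first half has no isolated collision, then $\|P\|\le e^{n/\ell^2}$, and
$\|QP\|\ge e^{-2n/\ell^2}\|Q\|\|P\|$. Otherwise we write $P=S\,D\Phi\,P'$, splitting at the last
isolated collision of the first half. By Lemma \ref{lem:yomdin},
$\|S\|\le n^Ce^{n/\ell^2}$. By (G3),
\[
\|QP\|\ge e^{-3\sqrt n}\,\|QS\|\,\|P'\|\ge e^{-3\sqrt n}\,n^{-C}\|S\|^{-2}\,\|Q\|\,\|P\| .
\]
In both cases $\log\|P\|+\log\|Q\|-\log\|QP\|\le Cn/\ell^2$. By \eqref{eq:lambda} and the
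Cauchy-Schwarz inequality, the negligible events contribute at most $CL\sqrt n$ to the mean of
this quantity. This proves \eqref{eq:double} and, with Lemma \ref{lem:initial}, the
proposition.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first build a percolating graph along which curves of trajectories can be steered (Lemmas
\ref{lem:perc} and \ref{lem:steer}). Next we show that typical orbits carry curves which are
long enough to enter this graph (Lemmas \ref{lem:exit} and \ref{lem:linear}). Finally we deduce
that an infinite cluster cannot serve two disjoint invariant sets of finite measure (Lemma
\ref{lem:glue}). Translation invariance will then exclude such sets altogether.

It is enough to work along a sequence with $\e\to0$ and $\mu\to\mu_\infty\in(\mu_c,\infty]$. We
fix a number $d_0\in(0,1/2]$, chosen in Lemma \ref{lem:perc}, and then a constant $C_*$ which is
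large in terms of $d_0$. Other constants may now depend on these two. We set $\kappa=1/100$.

\begin{definition}[Edge and window]
The pair $\{i,j\}$ is an edge if $d_0\le|c_i-c_j|\le2-d_0$ and if both intersection points $w$
of the unit circles about $c_i$ and $c_j$ satisfy
\[
\big||w-c_k|-1\big|>C_*\e\qquad\text{for all }k\ne i,j .
\]
The window $w$ is the component of $\overline{A_i}\cap\overline{A_j}$ near $w$. A continuous
curve crosses $w$ from $i$ to $j$ if it lies in the window and in $A_i$, and joins the two
boundary curves of $A_j$.
\end{definition}

A window is a curvilinear quadrilateral contained in $B(w,C_*\e/100)$, with area at least
$c\e^2$. A circle centered in its interior meets only $O_i$ and $O_j$, so it carries a flight
from each of them to the other. Clusters and degrees refer to the graph of edges. Let
$\mathcal I$ be the set of transitions whose obstacle has degree at least two and belongs to an
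infinite cluster.

\begin{lemma}\label{lem:perc}
{\rm(a)} Let $U\subset\{1/2\le|c|\le1\}$ satisfy $|U|\ge\e^{1/10}$ and $\mu|U|\to\infty$. With
$\PP^0$-probability tending to one, the obstacle at the origin has at least $c\mu|U|$ edges to
obstacles centered in $U$.

\noindent
{\rm(b)} For a suitable $d_0$, $\liminf\bn(\mathcal I)>0$. If $\mu=\bar\mu/\e$, then
$\bn(\mathcal I)\to1$.
\end{lemma}

\begin{proof}
(a) A center $c\in U$ gives an edge unless another center falls in a set $V(c)$, made of two
annuli of width $2C_*\e$. The probability of an edge is thus $e^{-\mu|V(c)|}$, which is bounded
below. For all but a fraction $O(\e^{1/4}/|U|)$ of the pairs $c,c'\in U$, the four intersection
points are at mutual distance at least $\e^{1/4}$. For such a pair,
$|V(c)\cap V(c')|=o(\e)$, and neither center lies in the set $V$ of the other. The variance of
the number of edges is therefore $o(\mu^2|U|^2)$, and Chebyshev's inequality applies.

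(b) We use the fact that, in a finitely dependent percolation on the square lattice with
density tending to one, a given site belongs to an infinite cluster with probability tending to
one \cite{LSS}. Each window contributes an area $c\e^2$ of transitions, so
\[
\bn(\mathcal I)\ge c\,\mu^{-1}\,\EE^0\big[\deg;\ \deg\ge2,\ \text{the cluster is infinite}\big].
\]

Suppose that $\mu_\infty=\infty$, and take $d_0=1/2$. Consider the squares of side $1/20$
centered on $\frac34\mathbb Z^2$. An obstacle in one of them is \emph{rich} if it has at least
$c'\mu$ edges into each of the four neighboring squares. For small $c'$, part (a) shows that
the expected fraction of rich obstacles tends to one. Call a square \emph{good} if it has fewer
than $c'\mu$ obstacles which are not rich. Squares are good with probability tending to one,
and with finite range of dependence. A rich obstacle has a rich neighbor in every good
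neighboring square. Hence, with $\PP^0$-probability tending to one, the obstacle at the origin
has degree at least $c'\mu$ and an infinite cluster. This proves the first claim. The second
follows because, when $\mu=\bar\mu/\e$, the law of the obstacles under $\bn$ is at most
$C\PP^0$.

Suppose now that $\mu_\infty<\infty$. Since $\mu_\infty>\mu_c$, the unit disks about the centers
cross a $3l\times l$ rectangle in the long direction with probability tending to one as
$l\to\infty$ \cite[Chapter 4]{MR}. Fix $l$ large, and then $d_0$ small. For small $\e$, with
probability close to one, every pair of centers near the rectangle at distance less than $2$ is
an edge. Arrange such rectangles along the bonds of a square lattice, so that crossings of
adjacent rectangles are joined. We obtain an infinite cluster whose obstacles of degree at
least two have a density bounded below.
\end{proof}

\begin{lemma}\label{lem:steer}
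Let a curve cross a window $w$ from $i$ to $j$, and let $w'\ne w$ be a window of an edge
$\{j,k\}$. Then the curve has a piece whose image under $\Phi_j$ crosses $w'$ from $j$ to $k$.
On this piece $\cos\varphi\ge\e$.
\end{lemma}

\begin{proof}
Along the curve, $\varphi$ goes from one of the values $\pm\pi/2$ to the other. The map
$\Phi_j$ increases the polar angle about $c_j$ by $\pi+2\varphi+O(\e)$, and it fixes the
endpoints. The image therefore starts in the window $w$, makes a full turn in
$\overline{A_j}$, and ends in $w$.

By the definition of an edge, $|w-w'|\ge C_*\e$. So the image traverses the sector of
half-angle $C_*\e/4$ around $w'$. The two sides of this sector lie on opposite sides of $A_k$,
which gives the required piece. On it, $2\cos\varphi=|q^+-q^-|\ge C_*\e/2$.
\end{proof}

\begin{definition}[Exit]
Let $z$ be a transition with $|\sin\gamma|\ge\e^{\kappa/2}$ and $\cos\varphi\ge\e^\kappa$, with
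incoming center $q$ and obstacle $i$. A test curve is a continuous curve in
$B(q,\e^{1+3\kappa})$ along which $\Delta=|\cdot-c_i|$ takes all values within $\e^{1+5\kappa}$
of $\Delta(q)$.

We call $z$ an exit if $z\in\mathcal I$ and there are $m\le K$ and a window $w$ of an edge
$\{i,j\}$ with the following property. Every test curve has a piece whose points make $m$
consecutive collisions with $O_i$, and whose image under $\Phi_i^m$ crosses $w$ from $i$ to
$j$. The set of exits is denoted by $\mathcal E$.
\end{definition}

\begin{lemma}\label{lem:exit}
We have $\bn(\mathcal I\setminus\mathcal E)\to0$.
\end{lemma}

\begin{proof}
By \eqref{eq:angles} we may assume the bounds on $\gamma$ and $\varphi$, and it is enough to
estimate probabilities under $\QQ$. Let $\omega_0$ be the polar angle of $q$. On a test curve
we have $\cos\varphi\ge\e^\kappa/2$, and after $l$ collisions the polar angle is
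$\omega_0+l\beta(\Delta)+O(\e)$. Along the curve, $\beta$ takes all values within
$c\e^{5\kappa}$ of $\beta(\Delta(q))$.

Suppose that $\mu\ge\e^{-1/4}$. We take $m=1$. It suffices to find a window whose polar angle is
within $c\e^{5\kappa}/2$ of $\omega_0+\beta(\Delta(q))$. The centers $c$ with
$1/2\le|c|\le1$ which give such an intersection point form a set of area $\asymp\e^{5\kappa}$.
The extra obstacle $c_-$ spoils only a subset of area $O(\e^{1-\kappa})$. Lemma
\ref{lem:perc}(a) provides the window.

Suppose that $\mu<\e^{-1/4}$. We take $m=\lceil\e^{-6\kappa}\rceil$. On $\mathcal I$ there is an
edge to some $c_j\ne c_-$. Let $w$ be one of its windows, with polar angle
$\omega\in[\omega_0,\omega_0+2\pi)$. The $m$-th image of a test curve makes several full turns,
so a piece of it crosses $w$. On this piece $m\beta=\omega-\omega_0+2\pi a+O(\e)$, for an
integer $|a|\le m+1$. For $1\le l<m$, the $l$-th image of the piece is within $C\e$ of the point
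$p_{a,l}$ of the unit circle with polar angle
\[
\omega_0+\tfrac lm(\omega-\omega_0+2\pi a).
\]
It suffices that $||p_{a,l}-c|-1|>\e^{1-\kappa}$ for all $a,l$ and all centers $c\ne0$.

We bound the expected number of failures, summed over all possible $c_j$. The centers other
than $c_j$ and $c_-$ contribute at most $C\mu^2m^2\e^{1-\kappa}$. A failure due to $c_j$ or
$c_-$ requires $p_{a,l}$ to be within $C\e^{1-2\kappa}$ of one of the four points where their
circles meet the unit circle. When $c_j$ is rotated about the origin, $p_{a,l}$ moves relative
to each of these points with a speed between $1/m$ and $1$. These failures therefore contribute
at most $C\mu m^3\e^{1-2\kappa}$. Both bounds tend to zero.
\end{proof}

We now bring in Proposition \ref{prop:lyap}. Where $\chi>0$, let $e^u$ be a unit vector in the
unstable Oseledets direction, and define
\[
\psi:=\lambda+\zeta-\log|De^u|\ \ge0 .
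\]
Where $\chi=0$, set $\psi=\lambda+\zeta$. By Proposition \ref{prop:lyap} and Lemma
\ref{lem:zeta}, $\int\psi\,d\bn=o(L)$. The maximal ergodic theorem shows that the set
\[
\mathcal H:=\Big\{z\in Y\ \Big|\ \sum_{j=1}^k\psi(G^{-j}z)\le\kappa Lk\ \text{ for all }k\ge1\Big\}
\]
satisfies $\bn(\mathcal H)\to1$. By \eqref{eq:lambda}, $\chi>0$ on $\mathcal H$.

For almost every $z$ with $\chi>0$, the vectors $u_k:=D^{(k)}(z)e^u(z)$ satisfy
$\sup_k\|D^{(k)}\|/|u_k|<\infty$, because the stable direction is contracted. We can thus
choose $e'\ne0$, orthogonal to $e^u$, with $|D^{(k)}e'|\le\e|u_k|$ for all $k\ge0$. Put
$s_0=\e^{1+4\kappa}$.

\begin{lemma}\label{lem:linear}
Let $G^tz\in\mathcal H$ with $t\ge1$. Then $|u_t|\ge\e^{-t/2}$, and the orbits with initial
centers
\begin{equation}\label{eq:rect}
q_0+(se^u+ye')/|u_t|,\qquad|s|,|y|\le s_0,
\end{equation}
follow the same obstacles as $z$ up to the collision $G^tz$. Their final centers $\Gamma(s,y)$
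satisfy
\[
\big|\partial_s\Gamma-u_t/|u_t|\big|\le\e^\kappa,\qquad|\partial_y\Gamma|\le2\e^\kappa .
\]
If moreover $G^tz\in\mathcal E$, then each $\Gamma(\cdot,y)$ is a test curve.
\end{lemma}

\begin{proof}
Let the subscript $k$ denote evaluation at $G^kz$, and set $\alpha_k=|u_k|/|u_t|$. Then
\[
\alpha_k=\exp\Big(-\sum_{i=k}^{t-1}(\lambda_i+\zeta_i-\psi_i)\Big).
\]
The case $k=0$ gives the bound on $|u_t|$. Since $d_k=\e e^{-\lambda_k-\zeta_k}$, the
definition of $\mathcal H$ and \eqref{eq:lambda} also give
\begin{equation}\label{eq:small}
3s_0\alpha_k/d_k\le3\,\e^{3\kappa}\,\e^{(t-k-1)/2},\qquad k<t .
\end{equation}

Let $\Gamma_k(s,y)$ be the center after $k$ steps. We prove by induction that
$\|D\Gamma_k-D\Gamma_k(0,0)\|\le\e^\kappa\alpha_k$. Assume this for all $k<j$. Then
$\|D\Gamma_k\|\le2\alpha_k$ and $|\Gamma_k-\Gamma_k(0,0)|\le3s_0\alpha_k$. By \eqref{eq:small},
the orbits stay in the balls of Definition \ref{def:radius}. Step $k$ creates an error at most
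$2\alpha_k\|D_k\|\cdot3s_0\alpha_k/d_k$ in the derivative, and each later step $i$ multiplies it
by at most $\|D_i\|$. Since $\psi\ge0$,
\[
\frac{\alpha_k}{\alpha_j}\prod_{i=k}^{j-1}\|D_i\|\le\exp\sum_{i=k}^{j-1}\psi_i
\le\e^{-\kappa(t-k)} .
\]
The total error at time $j$ is therefore at most
$6\e^{2\kappa}\alpha_j\sum_{i\ge0}\e^{i(1/2-\kappa)}\le\e^\kappa\alpha_j$. This closes the
induction.

Finally, the last step expands $u_{t-1}$ by a factor at least $\e^\kappa\|D_{t-1}\|$. By
\eqref{eq:step}, $u_t$ makes an angle $O(\e^{1-\kappa})$ with the line spanned by the vector
$(e^+)^\perp$ of that step. At an exit we thus have $|\partial_s\Delta|\ge\e^{\kappa/2}/2$,
while $|\Gamma(0,y)-\Gamma(0,0)|\le2\e^{1+5\kappa}$. The last assertion follows.
\end{proof}

\begin{definition}[Gate and open daisy]
A gate is an element of $\mathcal E\cap\mathcal H$. A backward gate is a gate for the
time-reversed motion. A daisy is open if its first collision is a gate and its last collision
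is a backward gate.
\end{definition}

A reflection of the plane turns the reversed motion into the original one. It preserves the law
of the obstacles and the definition of the graph. All our statements therefore hold backward in
time. The map from the first to the last collision of a daisy preserves $\nu$ and does not
change the obstacle. Hence
\begin{equation}\label{eq:open}
\bn(\text{first collision of an open daisy})\ge\bn(\mathcal I)-o(1).
\end{equation}

In the next lemma the configuration is fixed, and $|\cdot|$ denotes the area $dq$ on the set of
its collisions.

\begin{lemma}\label{lem:glue}
The following holds for almost every configuration. Let $Z_1,Z_2$ be $F$-invariant sets of
finite area. Suppose that $Z_1$ contains a set of gates of positive area, that $Z_2$ contains a
set of backward gates of positive area, and that all these lie on obstacles of one infinite
cluster. Then $|Z_1\cap Z_2|>0$.
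\end{lemma}

\begin{proof}
Constants in this proof may depend on the configuration and on $Z_1,Z_2$. Choose a compact set
$E_1\subset Z_1$ of gates with $|E_1|>0$, on which the obstacle, the integer $m$ and the window
of the exit are constant, and on which $|e'|$ can be taken constant. Choose $E_2\subset Z_2$ in
the same way for the reversed motion.

Fix an edge $\{j,j'\}$ of the cluster whose endpoints both have degree at least two, and one of
its windows $w_*$. Join the exit edge of $E_1$ to $\{j,j'\}$ by a walk in the graph which
reaches $j$ through a different edge and then goes to $j'$. By Lemma \ref{lem:steer}, every
test curve at a point of $E_1$ has a piece which follows this walk and ends up crossing $w_*$
from $j$ to $j'$. The number of collisions involved is fixed. On the piece, their composition
has bounded derivative, because $\cos\varphi\ge\e$ at each of them. For $E_2$ we choose a walk
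of the reversed motion which ends by crossing $w_*$ from $j'$ to $j$.

Since $|Z_1|<\infty$, the mean ergodic theorem gives $|E_1\cap F^{-n}E_1|\ge c$ for infinitely
many $n$. Fix such an $n$. For $z\in E_1\cap F^{-n}E_1$ we have $F^nz=G^tz$ with $t\ge n/K$.
The rectangle \eqref{eq:rect} lies in the disk of radius $r_z=2s_0/|u_t|$ around $z$, and
$r_z\to0$ uniformly as $n\to\infty$. By Vitali's covering lemma we can select disjoint disks of
this kind with $\sum_zr_z^2\ge c$.

For a selected $z$, follow the rectangle for $n$ collisions and then along the walk. Keep the
points which follow the walk with $\cos\varphi>\e/2$ and arrive in the interior of $w_*$. They
form a set $S_z$ of flights from $O_j$ to $O_{j'}$. The sets $S_z$ are disjoint, because they
are images of disjoint sets under the same power of $F$.

Regard $y$ as a function on $S_z$. By Lemma \ref{lem:linear}, each level $|y|<s_0$ contains, up
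to its endpoints, a curve crossing $w_*$ from $j$ to $j'$. The map from $(s,y)$ to the final
center has constant Jacobian $|e'|/|u_t|^2$ and bounded $s$-derivative. Hence
$|\nabla y|\le Cr_z^{-2}$ on $S_z$.

The same construction for $E_2$ and the reversed motion, with a large time $n'$, gives disjoint
sets $S'_{z'}$ of flights from $O_j$ to $O_{j'}$. They carry functions $y'$ with
$|\nabla y'|\le Cr_{z'}^{-2}$, and $\sum_{z'}r_{z'}^2\ge c$.

The level curves of $y$ join one pair of opposite sides of the window, and those of $y'$ join
the other pair. Any two of them therefore meet. Thus $(y,y')$ maps $S_z\cap S'_{z'}$ onto a set
containing $(-s_0,s_0)^2$, with Jacobian at most $Cr_z^{-2}r_{z'}^{-2}$. It follows that
$|S_z\cap S'_{z'}|\ge c\,r_z^2r_{z'}^2$. Summing, we get
\[
\Big|\bigcup_zS_z\cap\bigcup_{z'}S'_{z'}\Big|\ge c,
\]
with $c$ independent of $n$ and $n'$.

A point of $\bigcup_zS_z$ which is not in $Z_1$ comes from a point outside $E_1$, at distance
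at most $\sup_zr_z$ from $E_1$. Since $E_1$ is compact, the area of such points tends to zero as
$n\to\infty$. The same holds for $Z_2$ as $n'\to\infty$. Hence $|Z_1\cap Z_2|\ge c$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
We claim that almost every orbit which contains an open daisy is delocalized and chaotic. It is
chaotic because $\chi>0$ on $\mathcal H$ and each step lasts at most $2\pi K$.

To prove delocalization, fix the configuration. By Birkhoff's theorem, almost every orbit has
an asymptotic frequency $f_i$ of collisions with each $O_i$. We have $\sum_if_i\le1$ and
$\int f_i\,dq\le|A_i|$. If some $f_i$ is positive, we call \emph{home} of the orbit the
obstacle with the largest frequency, ties being broken by the lexicographic order of the
centers. The sets $Z_i$ of collisions with home $i$ are invariant and disjoint. Each of them is
an increasing union of the invariant sets $Z_i\cap\{f_i\ge1/k\}$, which have finite area.

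Let $\mathcal K$ be an infinite cluster. By Lemma \ref{lem:glue}, there is at most one $i$ such
that $Z_i$ contains a set of positive area of open daisies on $\mathcal K$. When there is one,
let every obstacle of $\mathcal K$ send a unit mass to $i$. This rule commutes with
translations, and each obstacle sends at most one unit. By the mass transport principle, each
obstacle almost surely receives a finite mass. Since $\mathcal K$ is infinite, there is no such
$i$.

Thus $f_i=0$ for all $i$ on almost every orbit with an open daisy. Flights last at most $2\pi$,
and by the ergodic theorem their average duration along the orbit is positive. So the fraction
of time spent in any bounded set tends to zero, which proves the claim.

Part (a) now follows from \eqref{eq:open}, Lemma \ref{lem:perc}(b) and \eqref{eq:susp}. The
statement on the mean square displacement follows by Fatou's lemma.

For part (b), let $\mu=\bar\mu/\e$. The limit of $\PP_\e(\mathcal C)$ follows from
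$|A_i|=(4\pi+o(1))\e$. Let $\mathcal B$ be the invariant set of collisions whose orbit contains
no open daisy. By \eqref{eq:open} and Lemma \ref{lem:perc}(b), the transitions in $\mathcal B$
have $\nu$-measure $o(\e)$. For each fixed $k$, therefore,
\[
\nu(\mathcal B)\le o(\e)+\nu(\text{none of the next }k\text{ collisions is a transition}).
\]
By \eqref{eq:twist}, for all but a fraction $o(1)$ of the initial collisions, the centers
$\Phi_{i_0}^l(q_0)$, $1\le l\le k$, are at mutual distance at least $\e^{1/4}$. The number of
other obstacles meeting one of these $k$ circles is then Poisson distributed, with mean
$4\pi\bar\mu k+o(1)$. With probability $1-o(1)$ no other obstacle touches $O_{i_0}$, and in
that case any such encounter forces a transition. Hence
\[
\limsup_{\e\to0}\ \nu(\mathcal B)/\e\le4\pi e^{-4\pi\bar\mu k}.
\]
Letting $k\to\infty$ and using \eqref{eq:susp}, we obtain
$\PP_\e(\mathcal C\cup\mathcal W)\to1$.
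\end{proof}

\end{document}
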